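\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\WW}{{\mathcal W}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ve}{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Boundary regularity without flatness]{Boundary regularity from the Beurling
transform and the Newtonian potential, without flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
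Let $U$ be the Newtonian potential of a bounded domain $\Omega\subset\R^n$. For $n=2$, the
trace-free part of $\nabla^2U$ is the Beurling transform $B\chi_\Omega$. We prove that if
$\Omega$ is Lipschitz, with any constant, then for all $\alpha>0$ and $1<p<\infty$,
$$\nabla^2U\in W^{\alpha,p}(\Omega)\quad\Longleftrightarrow\quad
\partial\Omega\text{ is of class }B_{p,p}^{1+\alpha-1/p}.$$
Tolsa obtained the direct implication for $n=2$, $1/p<\alpha\le1$ and small Lipschitz
constant. For $0<\alpha\leq1$ we also give a geometric characterization which is valid for
every bounded uniform domain, with no rectifiability assumption. In particular, a bounded
quasidisk $\Omega$ has Weil--Petersson boundary if and only if
$B\chi_\Omega\in W^{1,2}(\Omega)$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the Sobolev smoothness of the Beurling transform
of $\chi_\Omega$, measured inside $\Omega$, determines the Besov smoothness of
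$\partial\Omega$ even if the boundary is not known to be flat. The method works in every
dimension and for every order of smoothness.

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded domain, let $\Phi$ be the standard
fundamental solution of the Laplacian, $\Delta\Phi=\delta_0$, and put
$$U=\Phi*\chi_\Omega,\qquad T\chi_\Omega=\nabla^2U.$$
In the plane, the Beurling transform $Bf=-\frac1\pi\,{\rm p.v.}\frac1{z^2}*f$ satisfies
$B\chi_\Omega=U_{xx}-U_{yy}-2iU_{xy}$. Since $U_{xx}+U_{yy}=1$ in $\Omega$, the functions
$B\chi_\Omega$ and $T\chi_\Omega$ have comparable Sobolev seminorms on $\Omega$.

We call $\Omega$ a Lipschitz domain if there are $L,\rho>0$ and finitely many points
$\xi_i\in\partial\Omega$ such that the balls $B(\xi_i,\rho/4)$ cover $\partial\Omega$ and,
in suitable orthonormal coordinates $x=(x',x_n)$ centered at $\xi_i$, the set $\Omega$
agrees with $\{x_n<A_i(x')\}$ in $B(0,10(1+L)\rho)$. Here $A_i:\R^{n-1}\to\R$ is
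$L$-Lipschitz. The Lipschitz character consists of $L$, $\rho/\diam\Omega$ and the number of
charts. We write $V=\{x'\in\R^{n-1}:|x'|<2\rho\}$, and $N$ for the outward unit normal.

For planar Lipschitz domains and $1/p<\alpha\leq1$, Cruz and Tolsa \cite{CT} proved that
$N\in B_{p,p}^{\alpha-1/p}(\partial\Omega)$ implies $B\chi_\Omega\in W^{\alpha,p}(\Omega)$.
In the same range, Tolsa \cite[Theorem 1.1]{To} proved the reverse estimate
\begin{equation}\label{tolsa}
\|N\|_{\dot B_{p,p}^{\alpha-1/p}(\partial\Omega)}\lesssim
\|B\chi_\Omega\|_{\dot W^{\alpha,p}(\Omega)}+\mathcal H^1(\partial\Omega)^{2/p-\alpha},
\end{equation}
provided that $L$ is small. Prats \cite{Pr} extended the sufficient condition to integer
$\alpha$, for planar domains with $C^{\alpha-1,1}$ parameterizations. We know of no earlier
version of \eqref{tolsa} for large $L$, for $\alpha>1$, or for $n\geq3$. Our main theorem
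removes the three restrictions. The seminorms are defined in Section~\ref{sec2}.

\begin{theorem}\label{thmlip}
Let $\Omega\subset\R^n$ be a Lipschitz domain of diameter $1$, and let $\alpha>0$ and
$1<p<\infty$. Then
$$1+\|T\chi_\Omega\|_{\dot W^{\alpha,p}(\Omega)}\approx
1+\sum_i\|A_i\|_{B_{p,p}^{1+\alpha-1/p}(V)},$$
with constants depending only on $n$, the indices and the Lipschitz character.
\end{theorem}

Neither side is assumed to be finite. For $\alpha\le1$ we can also dispense with graphs. Put
$d(x)=\dist(x,\partial\Omega)$. A domain is \emph{$M$-uniform} if any two of its points $x,y$
are joined in it by a curve of length at most $M|x-y|$ whose points $z$ satisfy
$d(z)\geq M^{-1}\min(|z-x|,|z-y|)$. Lipschitz domains and quasidisks are uniform. Define
$$\beta(x,r)=\inf_G\frac{|(\Omega\triangle G)\cap B(x,r)|}{r^n},\qquad
\cB(\Omega)=\int_0^1\!\!\int_{\R^n}\beta(x,r)^p\,\frac{dx\,dr}{r^{1+\alpha p}},$$
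where $G$ runs over all half-spaces.

\begin{theorem}\label{thmunif}
Let $\Omega\subset\R^n$ be an $M$-uniform domain of diameter $1$, and let $0<\alpha\leq1$ and
$1<p<\infty$. Then
$$1+\|T\chi_\Omega\|_{\dot W^{\alpha,p}(\Omega)}^p\approx1+\cB(\Omega),$$
with constants depending only on $n$, the indices and $M$.
\end{theorem}

Some hypothesis such as uniformity is needed, because a domain with cusps can have
$B\chi_\Omega(z)=-z$ in $\Omega$. See Remark~\ref{remcusp}.

A \emph{chord-arc domain} is a uniform domain such that, for $\xi\in\partial\Omega$ and
$r\leq\diam\Omega$, the set $B(\xi,r)\setminus\overline\Omega$ contains a ball of radius
comparable to $r$ and $\mathcal H^{n-1}(\partial\Omega\cap B(\xi,r))\approx r^{n-1}$. Every
Lipschitz domain is of this type, so the next statement contains \eqref{tolsa}.

\begin{coro}\label{corca}
If $\Omega\subset\R^n$ is a bounded chord-arc domain, $1<p<\infty$ and $1/p<\alpha\leq1$, then
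$$\|N\|_{\dot B_{p,p}^{\alpha-1/p}(\partial\Omega)}+(\diam\Omega)^{n/p-\alpha}\approx
\|T\chi_\Omega\|_{\dot W^{\alpha,p}(\Omega)}+(\diam\Omega)^{n/p-\alpha},$$
with constants depending only on $n$, the indices and the chord-arc constants.
\end{coro}

Interest in these questions comes from the Beltrami equation, where one needs the operator
$B_\Omega f=\chi_\Omega B(\chi_\Omega f)$ to be bounded on $W^{\alpha,p}(\Omega)$; see
\cite{CMO,Pr,PS}. Part (a) below shows that the sufficient condition of
\cite[Theorem 1.2]{Pr} is necessary at every order. Part (b) concerns the critical exponent,
and adds one more description of Weil--Petersson curves to those of Bishop \cite{Bi}.

\begin{coro}\label{corqd}
Let $\Omega\subset\C$ be a bounded quasidisk.
\begin{itemize}
\item[(a)] Let $\alpha\in(0,1)\cup\mathbb N$ and $2/\min(\alpha,1)<p<\infty$. Then $B_\Omega$
is bounded on $W^{\alpha,p}(\Omega)$ if and only if $\Omega$ is a Lipschitz domain with
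$N\in B_{p,p}^{\alpha-1/p}(\partial\Omega)$.
\item[(b)] $B\chi_\Omega\in W^{1,2}(\Omega)$ if and only if $\partial\Omega$ is a
Weil--Petersson curve.
\end{itemize}
\end{coro}

The homogeneous estimate of \cite[Theorem 1.3]{To} does not need a small slope either. For a
\emph{special Lipschitz domain} $\Omega=\{x_n<A(x')\}$, with $A$ Lipschitz and compactly
supported, we set $U=\frac12\min(x_n,0)^2+\Phi*(\chi_\Omega-\chi_{\{x_n<0\}})$ and again
$T\chi_\Omega=\nabla^2U$.

\begin{theorem}\label{thmspec}
Let $\Omega$ be a special Lipschitz domain with $\|\nabla A\|_\infty\leq L$, and let $\alpha>0$
and $1<p<\infty$. Then
$$\|A\|_{\dot B_{p,p}^{1+\alpha-1/p}(\R^{n-1})}\leq C\,\|T\chi_\Omega\|_{\dot W^{\alpha,p}(\Omega)},$$
where $C$ depends only on $n$, the indices and $L$.
\end{theorem}

In \cite{To} the kernel is linearized, and the small slope serves to absorb the error. We use
the obstacle problem instead. From Taylor polynomials of $U$ at interior points we build a
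function $w\approx\dist(\cdot,\Omega)^2$ such that
$$\Delta w=\chi_{\{w>0\}}+g,$$
where $d^{-\alpha}g$ is controlled in $L^p$ by the Sobolev seminorm of $T\chi_\Omega$. The
places and scales where $\partial\Omega$ is far from flat are accounted for by $g$. Since
$w\geq0$, we can compare $w$ in $L^1$ with exact solutions whose free boundary is a polynomial
graph. The error obeys a linear decay inequality at every small scale, and we sum this
inequality. The constants come from compactness and are not explicit.

Several ingredients are borrowed. The link between continuation of potentials and
obstacle-type problems is classical, see Sakai \cite{Sa} and Caffarelli, Karp and Shahgholian
\cite{CKS}. A Liouville theorem from \cite{CKS} is our substitute for flatness. For Dini
continuous data, which covers $\alpha p>n$, the $C^1$ regularity of such free boundaries at
thick points is known \cite{ALS}; for $\alpha p<n$ our boundaries may be singular. The
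construction of $w$ is modeled on the extension method of Whitney and Jones \cite{Jo}. The
$L^1$ comparison by Kato's inequality goes back to \cite{Ka,BS}, and stability in measure for
the obstacle problem with rough data was used by Blank \cite{Bl}. The decay lemma follows De
Giorgi's scheme of compactness and linearization. As in \cite{CT,To,Pr}, Besov norms are
computed with Dorronsoro's coefficients \cite{Do}. For related characterizations by Riesz
transforms acting on the boundary, see \cite{MMV}.

Section~\ref{sec2} fixes the notation, and Section~\ref{sec3} constructs $w$ and the exact
solutions. Section~\ref{sec4} contains the decay lemma and Theorem~\ref{thmspec}.
Theorems~\ref{thmlip} and \ref{thmunif} are proved in Sections~\ref{sec5} and \ref{sec6}, and
the corollaries in Section~\ref{sec7}.

\section{Preliminaries}\label{sec2}

\subsection{Basic notation}
Throughout, $\Omega$ is an $M$-uniform domain which either has diameter $1$ and satisfies
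$0\in\overline\Omega$, or is a special Lipschitz domain. We put
$$\Omega^*=\R^n\setminus\overline\Omega,\qquad k=\lceil\alpha\rceil,\qquad s=\alpha-1/p,\qquad
B_r=B(0,r).$$
The constants implicit in $\lesssim$ and $\approx$ may depend on the parameters listed in the
theorems. Rescalings are denoted by $f_{\xi,r}(x)=r^{-2}f(\xi+rx)$. The function
$u=|x|^2/(2n)-U$ is harmonic in $\Omega$, and by Calder\'on--Zygmund theory
\begin{equation}\label{equ}
\Delta u=1-\chi_\Omega,\qquad\|\nabla^2u\|_{BMO}\leq C(n).
\end{equation}

\subsection{Uniform domains and Whitney cubes}
Following a uniform curve from a point near $\xi$ to a distant point, one finds $c_1=c_1(M)>0$
such that
\begin{equation}\label{cork}
\Omega\cap B(\xi,r)\text{ contains a ball of radius }c_1r
\quad\text{if }\xi\in\overline\Omega,\ 0<r\leq\diam\Omega.
\end{equation}
Thus $\partial\Omega$ is porous. Hence $|\partial\Omega|=0$, and there is $\kappa=\kappa(n,M)>0$
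such that
\begin{equation}\label{porous}
\#(X\cap B(\xi,r))\lesssim\tau^{\kappa-n}
\end{equation}
whenever $X\subset\partial\Omega$ is $\tau r$-separated and $0<\tau<1$ (see \cite{Lu}).

Let $\WW$ be a Whitney decomposition of the \emph{exterior} $\Omega^*$ into dyadic cubes, such
that the cubes $5Q$ lie in $\Omega^*$, have bounded overlap, and $d\approx\ell(Q)$ on $5Q$. We
call $Q,Q'$ neighbors if $2Q\cap2Q'\neq\varnothing$. Let $\{\varphi_Q\}$ be a partition of
unity on $\Omega^*$, with $\varphi_Q\geq0$ supported in $2Q$ and
$|\nabla^i\varphi_Q|\lesssim\ell(Q)^{-i}$. Choose $\xi_Q\in\partial\Omega$ nearest to $Q$ and
put $B_Q=B(\xi_Q,r_Q)$. Here $r_Q=C(n)\ell(Q)$, with $C(n)$ so large that $5Q\subset B_Q$ and
$\xi_{Q'}\in\frac12B_Q$ for all neighbors $Q'$ of $Q$.

\subsection{Sobolev spaces}
If $\alpha=k$, we set $\|f\|_{\dot W^{\alpha,p}(\Omega)}=\|\nabla^kf\|_{L^p(\Omega)}$. If
$\alpha=k-1+\nu$ with $0<\nu<1$, we fix $1<q<\infty$ with $\nu>n/p-n/q$ and set
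$$\|f\|_{\dot W^{\alpha,p}(\Omega)}=\|D^\nu\nabla^{k-1}f\|_{L^p(\Omega)},\qquad
D^\nu h(x)=\Bigl(\int_\Omega\frac{|h(x)-h(y)|^q}{|x-y|^{n+\nu q}}\,dy\Bigr)^{1/q}.$$
The norm of $W^{\alpha,p}(\Omega)$ also includes $\|\nabla^jf\|_{L^p(\Omega)}$ for $j<k$. Our
results hold for every such $q$. The value $q=p$ is always allowed. The value $q=2$ is the one
used in \cite{To}, and it is allowed in the range considered there. We will work with
$$\cI(\Omega)=\int_\Omega|\nabla^{k+2}u|^p\,d^{(k-\alpha)p}\,dx.$$

\begin{lemma}\label{lemsob}
We have $\cI(\Omega)\lesssim\|T\chi_\Omega\|_{\dot W^{\alpha,p}(\Omega)}^p$. Under the
hypotheses of Theorem~\ref{thmlip} or \ref{thmunif}, also
$\|T\chi_\Omega\|_{W^{\alpha,p}(\Omega)}^p\lesssim1+\cI(\Omega)$.
\end{lemma}

\begin{proof}
The function $h=\nabla^{k-1}T\chi_\Omega$ is harmonic in $\Omega$, and
$|\nabla h|=|\nabla^{k+2}u|$. For noninteger $\alpha$, the interior gradient estimate for
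$h-h(x)$ on $B(x,d(x)/2)$ gives $d(x)^{1-\nu}|\nabla h(x)|\lesssim D^\nu h(x)$. This proves the
first claim.

Next, $\|T\chi_\Omega\|_p\lesssim1$. If $k\geq2$, then $\Omega$ is Lipschitz, and Hardy's
inequality
$\|f\|_{L^p(\Omega)}\lesssim\|d\,\nabla f\|_{L^p(\Omega)}+\|f\|_{L^p(\Omega\cap\{d>c\})}$
bounds the $L^p$ norms of $\nabla^jT\chi_\Omega$, $j<k$, by $C(1+\cI(\Omega)^{1/p})$. Finally,
on a bounded uniform domain the norm $\|h\|_p+\|D^\nu h\|_p$ is equivalent to the one obtained
by restricting the integral in $D^\nu h(x)$ to $B(x,d(x)/2)$. This is \cite[Corollary 1]{Se};
see also \cite[Theorem 1.6]{PS} and Remark 1.7 in the arXiv version of that paper. The
restricted expression is at most $Cd(x)^{1-\nu}\sup_{B(x,d(x)/2)}|\nabla h|$. By the mean value
property, its $L^p$ norm is at most $C\cI(\Omega)^{1/p}$.
\end{proof}

\subsection{Besov spaces}
Let $\cP$ be the space of polynomials of degree at most $k$ on $\R^{n-1}$, with the norm
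$\|P\|=\sup_{|x'|\leq1}|P|$. For an $L$-Lipschitz function $A$, put
$$b(y,r)=\min_{P\in\cP}\frac1{r^n}\int_{|x'-y|<r}|A-P|\,dx'.$$
Note that $b\lesssim1$ and $0<1+s<k+1$. For compactly supported $A$, Dorronsoro's theorem
\cite{Do} gives
\begin{equation}\label{dorr}
\|A\|_{\dot B_{p,p}^{1+s}(\R^{n-1})}^p\approx
\int_0^\infty\!\!\int_{\R^{n-1}}b(y,r)^p\,\frac{dy\,dr}{r^{\alpha p}}.
\end{equation}
The space $B_{p,p}^{1+s}(V)$ is defined by restriction. Its description by local oscillations
\cite[Theorem 5.2.1]{Tr} gives, when $A(0)=0$,
\begin{equation}\label{dorrloc}
\iint_{|y|+r\leq2\rho}b(y,r)^p\,\frac{dy\,dr}{r^{\alpha p}}\lesssim\|A\|_{B_{p,p}^{1+s}(V)}^p
\lesssim1+\int_0^1\!\!\int_Vb(y,r)^p\,\frac{dy\,dr}{r^{\alpha p}}.
\end{equation}
On the boundary of a chord-arc domain, with $\sigma=\mathcal H^{n-1}|_{\partial\Omega}$ and
$0<s<1$, we set
$$\|N\|_{\dot B_{p,p}^s(\partial\Omega)}^p=
\iint\frac{|N(\xi)-N(\xi')|^p}{|\xi-\xi'|^{n-1+sp}}\,d\sigma(\xi)\,d\sigma(\xi').$$
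On a planar curve, the spaces of higher order are defined through arc length, as in \cite{Pr}.

\section{Auxiliary lemmas}\label{sec3}

\subsection{About global solutions}

\begin{lemma}\label{lemlim}
Let $\Omega_j$ be $M$-uniform domains with $0\in\partial\Omega_j$ and $\diam\Omega_j\to\infty$.
There is a connected open set $\Omega_\infty$ such that, along a subsequence,
$$\dist(\cdot,\Omega_j)\to\dist(\cdot,\Omega_\infty),\qquad
\dist(\cdot,\Omega_j^c)\to\dist(\cdot,\Omega_\infty^c)$$
locally uniformly, and $\chi_{\Omega_j}\to\chi_{\Omega_\infty}$ a.e. Moreover,
$0\in\partial\Omega_\infty$, $|\partial\Omega_\infty|=0$, and $\Omega_\infty$ satisfies
\eqref{cork} for all $r>0$.
\end{lemma}

\begin{proof}
By Arzel\`a--Ascoli, the two sequences subconverge to the distance functions of closed sets $F$
and $F'$, both containing $0$. Put $\Omega_\infty=\R^n\setminus F'$. Each compact subset of
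$\Omega_\infty$ lies in $\Omega_j$ for large $j$, so $\Omega_\infty\subset F$. Passing to the
limit in \eqref{cork}, we see that $\Omega_\infty\cap B(\xi,r)$ contains a ball of radius $c_1r$
for all $\xi\in F$ and $r>0$. Hence $F=\overline{\Omega_\infty}$, and
$|\partial\Omega_\infty|=0$ by the density theorem. The characteristic functions converge off
$\partial\Omega_\infty$. Uniform curves in $\Omega_j$ between two given points of
$\Omega_\infty$ subconverge to a curve in $\Omega_\infty$, so this set is connected.
\end{proof}

We need the following part of \cite[Theorem II]{CKS}, in which $v$ is not assumed to have a sign.

\begin{theorem*}[\cite{CKS}]
Let $O\subset\R^n$ be open, with nonempty boundary. Suppose that $\Delta v=\chi_O$ in $\R^n$,
$v=|\nabla v|=0$ off $O$, and $|v(x)|\leq C(1+|x|^2)$. Let $\delta(r)$ be the least width of a
slab containing $\{v=|\nabla v|=0\}\cap B_r$. If $\limsup_{r\to\infty}\delta(r)/r>0$, then
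$v=\frac12\dist(\cdot,G)^2$ for some half-space $G$.
\end{theorem*}

\begin{lemma}\label{lemliou}
Let $\Omega_\infty$ be as in Lemma~\ref{lemlim}. Suppose that $\nabla^2v\in BMO$,
$\Delta v=1-\chi_{\Omega_\infty}$, and $v$ equals a polynomial $\pi$ on $\Omega_\infty$. Then
$\overline{\Omega_\infty}$ is a closed half-space or $\R^n$, and
$v-\pi=\frac12\dist(\cdot,\Omega_\infty)^2$.
\end{lemma}

\begin{proof}
The mean of $|\nabla^2v|$ on $B_r$ is $O(\log r)$ as $r\to\infty$. By \eqref{cork} and the
equivalence of norms on polynomials, $\sup_{B_r}|\nabla^2\pi|=O(\log r)$. So $\pi$ has degree at
most $2$. It is harmonic, and we may subtract it and assume $\pi=0$. Now $\nabla^2v$ vanishes on
a fixed fraction of each $B_r$. By the John--Nirenberg inequality, the means of
$|\nabla^2v|^{2n}$ on the balls $B_r$ are bounded. As $v(0)=|\nabla v(0)|=0$, Morrey's inequality
gives $|v(x)|\leq C|x|^2$.

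If $\overline{\Omega_\infty}=\R^n$ we are done. Otherwise the theorem above applies with
$O=\R^n\setminus\overline{\Omega_\infty}$, by \eqref{cork}. Taking Laplacians,
$\chi_G=\chi_{\Omega_\infty}$ a.e., and so $\overline G=\overline{\Omega_\infty}$.
\end{proof}

\subsection{About defining functions}
A \emph{defining function} for $\Omega$, with constant $\Lambda$, is a function
$w\in C^{1,1}_{loc}(\R^n)$ such that
$$w=0\ \text{ on }\overline\Omega,\qquad w>0\ \text{ on }\Omega^*,\qquad|\nabla^2w|\leq\Lambda.$$
Its \emph{defect} is the bounded function $g=\Delta w-\chi_{\Omega^*}$, which vanishes a.e.\ off
$\Omega^*$. We put
$$\cJ(w)=\int_{\{d<\diam\Omega\}}|g|^p\,d^{-\alpha p}\,dx.$$
All our defining functions are produced by the next lemma.

\begin{lemma}\label{lemglue}
Suppose that each $Q\in\WW$ is labeled good or bad and carries a number $\ve_Q\geq0$, with
$\ve_Q\gtrsim1$ if $Q$ is bad. Suppose that each good $Q$ carries a function $w_Q$ with
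$\Delta w_Q=1$ and $w_Q\approx r_Q^2$ on $3Q$, and that for good neighbors
\begin{equation}\label{compat}
|w_Q-w_{Q'}|\lesssim(\ve_Q+\ve_{Q'})\,r_Q^2\quad\text{on }3Q\cap3Q'.
\end{equation}
Then there is a defining function with $\Lambda\lesssim1$ whose defect satisfies, for every
measurable set $F$,
\begin{equation}\label{gluesum}
\int_F|g|^p\,d^{-\alpha p}\,dx\lesssim\sum_{Q:\,2Q\cap F\neq\varnothing}\ve_Q^p\,r_Q^{n-\alpha p}.
\end{equation}
\end{lemma}

\begin{proof}
Put $w_Q=r_Q^2$ for bad $Q$. Let $w=\sum_Q\varphi_Qw_Q$ on $\Omega^*$ and $w=0$ elsewhere. By
interior estimates, $|\nabla^iw_Q|\lesssim r_Q^{2-i}$ on $2Q$ for $i\leq2$. So $w\approx d^2$,
$|\nabla w|\lesssim d$ and $|\nabla^2w|\lesssim1$ on $\Omega^*$, and $w$ is a defining function.

It suffices to show that $|g|\lesssim\sum_Q\ve_Q\chi_{2Q}$ on $\Omega^*$. This is clear at $x$ if
$x\in2Q$ for some bad $Q$. Otherwise take $Q\ni x$ and write
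$w-w_Q=\sum_{Q'}\varphi_{Q'}(w_{Q'}-w_Q)$ near $x$, the sum being over the cubes with $x\in2Q'$.
Each difference is harmonic on a ball $B(x,cr_Q)\subset3Q\cap3Q'$. So \eqref{compat} and interior
estimates give the required bound for $g(x)=\Delta(w-w_Q)(x)$.
\end{proof}

\begin{lemma}\label{lemw}
There is a defining function with $\Lambda\lesssim1$ and $\cJ(w)\lesssim1+\cI(\Omega)$. For a
special Lipschitz domain, the term $1$ can be omitted.
\end{lemma}

\begin{proof}
Let $K$ be a large constant. If $Kr_Q>\diam\Omega$, put $\ve_Q=1$. Otherwise put
$$W_Q=\{x\in\Omega\cap KB_Q:\,d(x)>r_Q/K\},\qquad
\ve_Q=r_Q^{k-n}\int_{W_Q}|\nabla^{k+2}u|\,dx.$$
Call $Q$ good if $\ve_Q\leq1/K$. For good $Q$, take a ball $B(z_Q,c_1r_Q)\subset\Omega\cap B_Q$,
let $\pi_Q$ be the Taylor polynomial of $u$ of degree $k+1$ at $z_Q$, and set $w_Q=u-\pi_Q$. Since
$\pi_Q$ is harmonic, $\Delta w_Q=1$ on $3Q$.

We claim that, for all $K\geq K_0(n,k,M)$ and all good $Q$,
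\begin{equation}\label{positive}
d^2/4\leq w_Q\leq d^2\quad\text{on }3Q.
\end{equation}
If not, take counterexamples with $K=K_j\to\infty$, and rescale so that $B_Q=B_1$. We obtain
domains $\Omega_j$ as in Lemma~\ref{lemlim}, functions $u_j$ satisfying \eqref{equ}, and their
Taylor polynomials $\pi_j$ at points $z_j$ with $B(z_j,c_1)\subset\Omega_j\cap B_1$. Subtracting a
harmonic polynomial of degree at most $2$ from $u_j$ does not change $u_j-\pi_j$. So we may assume
that $u_j(0)=|\nabla u_j(0)|=0$ and that the mean of $\nabla^2u_j$ on $B_1$ is bounded. Then $u_j$
is bounded in $W^{2,2n}_{loc}$. Along a subsequence, $z_j\to z\in\Omega_\infty$ and $u_j\to v$
locally uniformly, with $\nabla^2v\in BMO$ and $\Delta v=1-\chi_{\Omega_\infty}$.

Every compact subset of $\Omega_\infty$ eventually lies in the rescaled set $W_Q$, on which the
integral of $|\nabla^{k+2}u_j|$ is at most $1/K_j$. Since $\Omega_\infty$ is connected, $v$ equals
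there a polynomial $\pi$ of degree at most $k+1$, and $\pi_j\to\pi$. By Lemma~\ref{lemliou},
$u_j-\pi_j-\frac12\dist(\cdot,\Omega_j)^2\to0$ uniformly on $B_1$. But
$\dist(\cdot,\Omega_j)\geq c(n)$ on the rescaled cube $3Q$. So \eqref{positive} holds for large
$j$, a contradiction.

To check \eqref{compat}, join $z_Q$ to $z_{Q'}$ by a uniform curve $\Gamma$. Its length is
$\lesssim r_Q$ and $d\gtrsim r_Q$ on it, with constants independent of $K$. Fix $K\geq K_0$ so
large that $B(z,d(z)/2)\subset W_Q$ for $z\in\Gamma$. The mean value property gives
$|\nabla^{k+2}u|\lesssim\ve_Qr_Q^{-k}$ on $\Gamma$. The Taylor polynomial $\pi_z$ of degree $k+1$ at
$z$ satisfies $|\nabla_z\pi_z(x)|\lesssim|\nabla^{k+2}u(z)|\,|x-z|^{k+1}$. Integrating along
$\Gamma$, we get $|\pi_Q-\pi_{Q'}|\lesssim\ve_Qr_Q^2$ on $B_Q$.

So Lemma~\ref{lemglue} applies. The sets $W_Q$ have bounded overlap and $d\approx r_Q$ on $W_Q$.
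By H\"older's inequality,
$$\sum_{Kr_Q\leq\diam\Omega}\ve_Q^p\,r_Q^{n-\alpha p}\lesssim
\sum_{Kr_Q\leq\diam\Omega}r_Q^{(k-\alpha)p}\int_{W_Q}|\nabla^{k+2}u|^p\,dx\lesssim\cI(\Omega).$$
There are no other cubes in the special Lipschitz case. If $\diam\Omega=1$, the other cubes for
which $2Q$ meets $\{d<1\}$ have size $\approx1$, and their number is bounded.
\end{proof}

The next lemma is a local converse.

\begin{lemma}\label{lemback}
Let $\diam\Omega=1$, $\xi\in\partial\Omega$, $0<t\leq4$, and let $w$ be a defining function. Then,
with a constant depending also on $t$ and $\Lambda$,
$$\int_{\Omega\cap B(\xi,t/2)}|\nabla^{k+2}u|^p\,d^{(k-\alpha)p}\,dx\lesssim
1+\int_{B(\xi,t)}|g|^p\,d^{-\alpha p}\,dx.$$
\end{lemma}

\begin{proof}
Put $g_0=g\chi_{B(\xi,t)}$. The function $u-w+\Phi*g_0$ is harmonic and bounded by a constant on
$B(\xi,t)$. For $x\in\Omega$ and $y\in\Omega^*$ we have $|x-y|\geq\max(d(x),d(y))$. Since $w=0$ on
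$\Omega$ and $k\geq\alpha$, for $x\in\Omega\cap B(\xi,t/2)$ we get
$$d(x)^{k-\alpha}|\nabla^{k+2}u(x)|\lesssim1+\int_{\Omega^*}\frac{|g_0(y)|}{|x-y|^{n+\alpha}}\,dy.$$
If $0\leq f\in L^{p'}(\Omega)$ and $y\in\Omega^*$, then
$\int_\Omega f(x)|x-y|^{-n-\alpha}dx\lesssim d(y)^{-\alpha}f^*(y)$, where $f^*$ is the
Hardy--Littlewood maximal function. The lemma follows by duality.
\end{proof}

\subsection{About model solutions}
Let $\cL\subset\cP$ be the set of linear functions $x'\mapsto e\cdot x'$ with $|e|\leq L$.

\begin{lemma}\label{lemck}
There is $\eta=\eta(n,k,L)\in(0,1/4)$ such that, for $\cA=\{P\in\cP:\dist(P,\cL)\leq\eta\}$, there
is a positive real analytic function $a(P,x)$ on a neighborhood of $\cA\times\overline{B_1}$ for
which
$$v_P(x)=(x_n-P(x'))^2\,a(P,x)\quad\text{satisfies}\quad\Delta_xv_P=1.$$
\end{lemma}

\begin{proof}
Regard the coefficients of $P$ as additional variables. The hypersurface $\{x_n=P(x')\}$ in
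$\cP\times\R^n$ is noncharacteristic for $\Delta_x$. By the Cauchy--Kovalevskaya theorem,
$\Delta_xv=1$ has an analytic solution near it with zero Cauchy data. Thus
$v=(x_n-P(x'))^2a_0$ with $a_0$ analytic, and $a_0=\frac12(1+|\nabla P|^2)^{-1}$ on the
hypersurface. The compact set $\cL\times\{0\}$ lies on the hypersurface. So for some $\delta>0$,
$a_0$ is defined and positive when $\dist(P,\cL)<\delta$ and $|x|<2\delta$. Take
$a(P,x)=a_0(\delta P(\cdot/\delta),\delta x)$. The map $P\mapsto\delta P(\cdot/\delta)$ fixes
$\cL$, so this works for small $\eta$.
\end{proof}

The set $\cA$ is compact and convex. On a convex open set which meets the graph of $P$, there is
at most one solution of $\Delta v=1$ with zero Cauchy data on that graph. Hence $P\mapsto v_P$
commutes with translations and dilations on such sets. Put
$$m_P(x)=(x_n-P(x'))_+^2\,a(P,x).$$
This function is $C^{1,1}$ jointly in $(P,x)$, and $\Delta m_P=\chi_{\{m_P>0\}}$. For affine $P$ we
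have $a=\frac12(1+|\nabla P|^2)^{-1}$, and we use this formula to define $v_P$ and $m_P$ for all
affine $P$.

\begin{lemma}\label{lemkato}
Let $w,m\in C^{1,1}(B_1)$ be nonnegative, with $\Delta w=\chi_{\{w>0\}}+g$ and
$\Delta m=\chi_{\{m>0\}}$. Put $Z=\{w>0\}\triangle\{m>0\}$. Then
$$|Z\cap B_{3/4}|+\|\Delta(w-m)\|_{L^1(B_{3/4})}\leq
C(n)\bigl(\|w-m\|_{L^1(B_1)}+\|g\|_{L^1(B_1)}\bigr).$$
\end{lemma}

\begin{proof}
On $Z$ we have $\operatorname{sgn}(w-m)=\chi_{\{w>0\}}-\chi_{\{m>0\}}$. So Kato's inequality gives
$$\Delta|w-m|\geq\operatorname{sgn}(w-m)\,\Delta(w-m)\geq\chi_Z-|g|$$
in the sense of distributions. Test this with a cutoff function, and use
$|\Delta(w-m)|\leq\chi_Z+|g|$.
\end{proof}

\begin{lemma}\label{lemhalf}
Let $\lambda,\lambda'$ be affine functions with unit gradient whose zero sets meet
$\overline{B(x,\tau r)}$, where $\tau<1$. Then
$$\sup_{B(x,r)}|\lambda-\lambda'|\leq C(n,\tau)\,r^{1-n}\,
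\bigl|(\{\lambda<0\}\triangle\{\lambda'<0\})\cap B(x,r)\bigr|.$$
\end{lemma}

\begin{proof}
Assume that $B(x,r)=B_1$ and $\lambda=x_n-t$. We may suppose that the measure on the right is
small. By compactness, $\lambda'$ is then close to $\lambda$. So
$\lambda'=(x_n-P)(1+|\nabla P|^2)^{-1/2}$ with $P$ affine and close to $t$. The measure is at least
$\int_{|x'|<c(\tau)}|P-t|\,dx'\gtrsim\|P-t\|$.
\end{proof}

\section{The main lemma and the proof of Theorem \ref{thmspec}}\label{sec4}

Let $w$ be a defining function with constant $\Lambda$, let $\xi\in\partial\Omega$ and $r>0$. We
treat two settings together.
\begin{itemize}
\item[(L)] In $B(\xi,r)$, the set $\Omega$ agrees with $\{x_n<A(x')\}$ for some $L$-Lipschitz $A$.
The \emph{models} are the functions $m_P$, $P\in\cA$.
\item[(U)] $k=1$, and $\Omega$ is only assumed to be $M$-uniform. The \emph{models} are the
functions $\frac12\dist(\cdot,G)^2$, where $G$ is any half-space.
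\end{itemize}
Define
$$E(\xi,r)=\min_{m\text{ model}}\|w_{\xi,r}-m\|_{L^1(B_1)},\qquad
\gamma(\xi,r)=\frac1{r^n}\int_{B(\xi,r)}|g|\,dx.$$
Since $|w_{\xi,r}|\leq\Lambda$ on $B_1$, we always have $E\leq C(n,\Lambda)$. In setting (U),
Lemma~\ref{lemkato} gives
\begin{equation}\label{betaE}
\beta(\xi,3r/4)\lesssim E(\xi,r)+\gamma(\xi,r).
\end{equation}
In setting (L), write $\xi_y=(y,A(y))$ and $c_2=1/(4+4L)$. Over $\{|x'|<c_2\}$, the rescaled graph
of $A$ and the graphs of all $P\in\cA$ lie in $B_{3/4}$. So the same lemma gives
\begin{equation}\label{bE}
b(y,c_2r)\lesssim E(\xi_y,r)+\gamma(\xi_y,r).
\end{equation}

\begin{lemma}[\bf Main Lemma]\label{mainlemma}
There is $C_0=C_0(n,k)$ with the following property. For every $0<\theta\leq1/16$ there is
$K\geq2$, depending only on $\theta,n,k,M,L,\Lambda$, such that in both settings
$$E(\xi,\theta r)\leq C_0\,\theta^kE(\xi,r)+K^{n+1}\gamma(\xi,Kr)
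\qquad\text{whenever }Kr\leq\diam\Omega.$$
\end{lemma}

No smallness of $E$ or $\gamma$ is required. We first deduce the theorem on special Lipschitz
domains.

\begin{proof}[\bf Proof of Theorem \ref{thmspec}]
Take $w$ from Lemma~\ref{lemw}. Fix $\mu$ with $\max(s,0)<\mu<k$, and then $\theta$ with
$C_0\theta^k\leq\theta^\mu$. Apply the Main Lemma at the radii $\theta^{-i}r$, $1\leq i\leq j$. By
\eqref{bE} and the boundedness of $E$,
\begin{equation}\label{iterate}
b(y,c_2r)\lesssim\theta^{j\mu}+\sum_{i=0}^j\theta^{i\mu}\,\gamma(\xi_y,K\theta^{-i}r).
\end{equation}
By H\"older's inequality and Fubini's theorem,
$\int\gamma(\xi_y,t)^p\,dy\lesssim t^{-1}\int_{\{d<t\}}|g|^p\,dx$. Hence
\begin{equation}\label{gammaJ}
\int_0^{\diam\Omega}\!\!\int\gamma(\xi_y,t)^p\,\frac{dy\,dt}{t^{\alpha p}}\lesssim\cJ(w).
\end{equation}
Let $j\to\infty$ in \eqref{iterate} and take norms in $L^p(r^{-\alpha p}dy\,dr)$. By \eqref{gammaJ}
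and a change of variable, the $i$-th term has norm at most $C\theta^{i(\mu-s)}\cJ(w)^{1/p}$. The
series converges, so \eqref{dorr} gives
$\|A\|_{\dot B_{p,p}^{1+s}}^p\lesssim\cJ(w)\lesssim\cI(\Omega)$. Now use Lemma~\ref{lemsob}.
\end{proof}

\begin{proof}[\bf Proof of the Main Lemma \ref{mainlemma}]
The constant $C_0$ is chosen at the end. Suppose that for some $\theta$ the inequality fails with
$K=j$, for every $j\geq2$. After rescaling, $\xi=0$ and $r=1$. We have domains $\Omega_j$ with
$\diam\Omega_j\geq j$, and defining functions $w_j$ with defects $g_j$, such that
\begin{equation}\label{contra}
\ve_j:=E_j(0,\theta)>C_0\theta^kE_j(0,1)+j\,\|g_j\|_{L^1(B_j)}.
\end{equation}
We pass to subsequences freely.

\smallskip\noindent\emph{Step 1: the limit is flat.}
The numbers $\ve_j$ are bounded, so $g_j\to0$ in $L^1_{loc}$. Let $\Omega_\infty$ be given by
Lemma~\ref{lemlim}. The functions $w_j$ converge locally uniformly to a function $w_\infty$ with
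bounded Hessian, which vanishes on $\Omega_\infty$ and satisfies
$\Delta w_\infty=1-\chi_{\Omega_\infty}$. By Lemma~\ref{lemliou},
$w_\infty=\frac12\dist(\cdot,\Omega_\infty)^2$, and $\overline{\Omega_\infty}$ is a half-space or
$\R^n$. In setting (L), $\Omega_\infty$ agrees in $B_1$ with the region below an $L$-Lipschitz graph
through $0$, so $\overline{\Omega_\infty}=\{x_n\leq P_\infty(x')\}$ with $P_\infty\in\cL$. In both
settings $(w_\infty)_{0,\theta}$ agrees on $B_1$ with a model. Therefore $\ve_j\to0$.

Let $m_j$ be a model attaining $E_j(0,1)$. By \eqref{contra}, $m_j\to w_\infty$ in $L^1(B_1)$. In
setting (L), $m_j=m_{P_j}$. Since $\cA$ is compact and $m_P$ determines $P$, we have
$P_j\to P_\infty$. In setting (U), $m_j=\frac12(x\cdot\omega_j-t_j)_+^2$ with $|\omega_j|=1$. We may
take $t_j\leq1$, and $t_j$ is bounded below. After a fixed rotation, $\omega_j\to e_n$ and $t_j$
converges. So in both settings
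$$m_j=m_{P_j},\qquad P_j\to P_\infty,\qquad P_\infty\text{ is affine},\qquad
w_\infty=m_{P_\infty}\text{ on }B_1.$$
Let $\Pi$ be the graph of $P_\infty$, and let $\Pi^+$ and $\Pi^-$ be the open half-spaces above and
below it.

\smallskip\noindent\emph{Step 2: linearization.}
Put $h_j=(w_j-m_j)/\ve_j$. By \eqref{contra},
$$\|h_j\|_{L^1(B_1)}\leq(C_0\theta^k)^{-1},\qquad\|g_j/\ve_j\|_{L^1(B_1)}\leq1/j.$$
By Lemma~\ref{lemkato}, $\Delta h_j$ is bounded in $L^1(B_{3/4})$. So $h_j$ is bounded in
$W^{1,t}(B_{1/2})$ for a fixed $t\in(1,\frac n{n-1})$, and it converges in $L^1(B_{1/2})$ to some
$h\in W^{1,t}(B_{1/2})$.

On a compact subset of $\Pi^+\cap B_{1/2}$, both $w_j$ and $m_j$ are positive for large $j$, and
then $\Delta h_j=g_j/\ve_j$ there. Thus $h$ is harmonic in $\Pi^+\cap B_{1/2}$. Almost every point
of $\Pi^-\cap B_{1/2}$ lies in $\Omega_\infty$, and at such a point $w_j=m_j=0$ for large $j$. Thus
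$h=0$ a.e.\ in $\Pi^-\cap B_{1/2}$. In particular, $h$ has zero trace on $\Pi$.

It follows that there is a harmonic polynomial $H$ of degree at most $k+1$, vanishing on $\Pi$,
such that
\begin{equation}\label{taylor}
\theta^{-n-2}\|h-H\chi_{\Pi^+}\|_{L^1(B_\theta)}\leq C_1\theta^k\|h\|_{L^1(B_{1/2})}\leq C_1/C_0,
\end{equation}
with $C_1=C_1(n,k)$. Indeed, if $\Pi$ misses $B_\theta$, then $B_\theta\subset\Pi^-$ because
$w_\infty(0)=0$, and we take $H=0$. Otherwise pick $z\in\Pi\cap B_\theta$. The odd reflection of
$h|_{\Pi^+}$ is harmonic on $B(z,1/4)$, and $B_\theta\subset B(z,2\theta)\subset B(z,1/8)$. We take
for $H$ its Taylor polynomial of degree $k+1$ at $z$.

\smallskip\noindent\emph{Step 3: correction of the model.}
Define $R\in\cP$ by
$$R(x')=-(1+|\nabla P_\infty|^2)\,\partial_nH(x',P_\infty(x')).$$
The function $\dot v=\partial_\ve v_{P_\infty+\ve R}|_{\ve=0}$ is harmonic. By the formula for
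$v_P$, on $\Pi$ it satisfies $\dot v=0$ and $\partial_n\dot v=-2aR=\partial_nH$. So $\dot v=H$ by
uniqueness (if $H=0$, both vanish). Since $m_P(x)$ is $C^1$ in $(P,x)$,
$$\frac{m_{P_j+\ve_jR}-m_{P_j}}{\ve_j}\to H\chi_{\Pi^+}\quad\text{uniformly on }B_{1/2}.$$
For large $j$, the function $(m_{P_j+\ve_jR})_{0,\theta}$ is a model. In setting (U) this holds
because $R$ is affine. In setting (L) it holds because
$\theta^{-1}(P_j+\ve_jR)(\theta\,\cdot)\to P_\infty\in\cL$. Using it as a competitor and applying
\eqref{taylor},
$$1=\frac{E_j(0,\theta)}{\ve_j}\leq
\theta^{-n-2}\Bigl\|h_j-\frac{m_{P_j+\ve_jR}-m_{P_j}}{\ve_j}\Bigr\|_{L^1(B_\theta)}
\leq\frac{C_1}{C_0}+o(1).$$
This is impossible if $C_0=2C_1$.
\end{proof}

\section{The proof of Theorem \ref{thmlip}}\label{sec5}

Fix a chart, use its coordinates, and write $A=A_i$. We will prove
\begin{gather}
\|A\|_{B_{p,p}^{1+s}(V)}^p\lesssim1+\cI(\Omega),\label{lip1}\\
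\int_{\Omega\cap B_{\rho/2}}|\nabla^{k+2}u|^p\,d^{(k-\alpha)p}\,dx\lesssim
1+\|A\|_{B_{p,p}^{1+s}(V)}^p.\label{lip2}
\end{gather}
At the points of $\Omega$ outside all the balls $B(\xi_i,\rho/2)$ we have $d\geq\rho/4$, and so
$|\nabla^{k+2}u|\lesssim1$. Thus the theorem follows from these two estimates and
Lemma~\ref{lemsob}.

\begin{proof}[\bf Proof of \eqref{lip1}]
Choose $w,\mu,\theta,K$ as in the proof of Theorem~\ref{thmspec}, and let $r_0=\min(\rho,1/K)$. For
$y\in V$, the inequality \eqref{iterate} holds as long as $\theta^{-j}r\leq r_0$. For $r\leq r_0$ we
take the largest such $j$, so that $\theta^{j\mu}\lesssim r^\mu$. As $\mu>s$, this term belongs to
$L^p(r^{-\alpha p}dy\,dr)$ on $V\times(0,r_0)$. The other terms are estimated by \eqref{gammaJ}, as
before. Since $b\lesssim1$ at the remaining scales,
$$\int_0^1\!\!\int_Vb(y,r)^p\,\frac{dy\,dr}{r^{\alpha p}}\lesssim1+\cJ(w)\lesssim1+\cI(\Omega).$$
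Now apply \eqref{dorrloc}.
\end{proof}

\begin{proof}[\bf Proof of \eqref{lip2}]
We glue model solutions together. Let $K$ be a new large constant. Call $Q\in\WW$ small if
$|\xi_Q|<3\rho/2$ and $10Kr_Q\leq\rho$. For small $Q$, write $\xi_Q=(y_Q,A(y_Q))$, let $P_Q$ attain
$b(y_Q,Kr_Q)$, and put
$$f^Q(x')=\frac{f(y_Q+r_Qx')-A(y_Q)}{r_Q},\qquad
\ve_Q=K^nb(y_Q,Kr_Q)=\int_{|x'|<K}|A^Q-P_Q^Q|\,dx'.$$
For the other cubes put $\ve_Q=1$. Call $Q$ good if $\ve_Q\leq1/K$.

As $K\to\infty$, uniformly over all $L$-Lipschitz $A$ and all good cubes,
\begin{equation}\label{nearlin}
\dist(P_Q^Q,\cL)+\sup_{|x'|\leq1}|A^Q-P_Q^Q|\to0.
\end{equation}
Indeed, along any sequence with $K\to\infty$, the functions $A^Q$ subconverge locally uniformly to
an $L$-Lipschitz function vanishing at $0$. The polynomials $P_Q^Q$ have the same limit in
$L^1_{loc}(\R^{n-1})$. So the limit is a globally $L$-Lipschitz polynomial vanishing at $0$, that
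is, an element of $\cL$.

For $K$ large and $Q$ good, we may therefore define on $B_Q$
$$w_Q(x)=r_Q^2\,v_{P_Q^Q}\bigl((x-\xi_Q)/r_Q\bigr).$$
On $3Q$ we have $x_n-A(x')\geq d(x)\gtrsim r_Q$. By \eqref{nearlin}, $x_n-P_Q(x')\approx r_Q$
there, and so $w_Q\approx r_Q^2$.

Let $Q'$ be a good neighbor of $Q$. Comparing both polynomials with $A^Q$ on the unit ball of
$\R^{n-1}$, we get
$$\|P_Q^Q-P_{Q'}^Q\|\leq C(n,k)(\ve_Q+\ve_{Q'}).$$
In particular $P_{Q'}^Q\in\cA$ if $K$ is large. The convex set $B_Q\cap B_{Q'}$ meets the graph of
$P_{Q'}$, by \eqref{nearlin} and because $\xi_{Q'}\in\frac12B_Q$. By uniqueness,
$w_{Q'}(x)=r_Q^2\,v_{P_{Q'}^Q}((x-\xi_Q)/r_Q)$ on this set. Since $v_P$ is Lipschitz in $P\in\cA$,
we obtain \eqref{compat}. We now fix $K$ and take $w$ from Lemma~\ref{lemglue}.

For small $Q$, consider the region $\{(y,r):|y-y_Q|<r_Q,\ 2Kr_Q<r<4Kr_Q\}$. On it we have
$\ve_Q\lesssim b(y,r)$ and $|y|+r\leq2\rho$. Its measure with respect to $r^{-\alpha p}dy\,dr$ is
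comparable to $r_Q^{n-\alpha p}$, and these regions have bounded overlap. The cubes which are not
small and for which $2Q$ meets $B_\rho$ have size $\approx1$, and their number is bounded. So
\eqref{gluesum} and \eqref{dorrloc} give
$$\int_{B_\rho}|g|^p\,d^{-\alpha p}\,dx\lesssim1+\|A\|_{B_{p,p}^{1+s}(V)}^p.$$
Lemma~\ref{lemback} finishes the proof.
\end{proof}

\section{The proof of Theorem \ref{thmunif}}\label{sec6}

Here $k=1$. By Lemma~\ref{lemsob}, we have to compare $\cI(\Omega)$ with $\cB(\Omega)$.

\begin{proof}[\bf Proof that $\cB(\Omega)\lesssim1+\cI(\Omega)$]
Take $w$ from Lemma~\ref{lemw} and work in setting (U). Let $\theta$ be small and let $K$ be given
by the Main Lemma. Put $r_i=(2K)^{-1}(\theta/2)^i$ for $i\geq0$, let $X_i$ be a maximal
$r_i$-separated subset of $\partial\Omega$, and set
$$S_i=r_i^{n-\alpha p}\sum_{\xi\in X_i}E(\xi,4r_i)^p,\qquad
\Theta_i=r_i^{-\alpha p}\int_{\{d<2Kr_i\}}|g|^p\,dx.$$
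Each $S_i$ is finite. Summing a geometric series, $\sum_i\Theta_i\leq C(\theta)\cJ(w)$.

To each $\xi'\in X_{i+1}$ assign a point $\xi\in X_i$ with $|\xi-\xi'|<r_i$. The class of models is
invariant under translations and dilations, so $E(\xi',2r_i)\leq2^{n+2}E(\xi,4r_i)$. Since
$4r_{i+1}=2\theta r_i$, the Main Lemma gives
$$E(\xi',4r_{i+1})\leq2^{n+2}C_0\,\theta\,E(\xi,4r_i)+K^{n+1}\gamma(\xi',2Kr_i).$$
By \eqref{porous}, each $\xi$ is assigned to at most $C\theta^{\kappa-n}$ points. Therefore
$$S_{i+1}\leq C\,\theta^{\kappa+(1-\alpha)p}S_i+C(\theta)\,\Theta_i,$$
with $C$ independent of $\theta$. Fix $\theta$ so that the first coefficient is at most $1/2$. As
$S_0\lesssim1$, we get $\sum_iS_i\lesssim1+\cJ(w)$.

Let $r_{i+1}<r\leq r_i$. If $\beta(x,r)\neq0$, then $d(x)<r$, and so $B(x,r)\subset B(\xi,3r_i)$ for
some $\xi\in X_i$. By \eqref{betaE}, $\beta(x,r)\lesssim E(\xi,4r_i)+\gamma(\xi,4r_i)$. So these
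scales contribute at most $C(S_i+\Theta_i)$ to $\cB(\Omega)$. The scales $r>r_0$ contribute at most
a constant.
\end{proof}

\begin{proof}[\bf Proof that $\cI(\Omega)\lesssim1+\cB(\Omega)$]
Choose dimensional constants $C_2<C_3$ such that, for all neighbors $Q,Q'$,
$$B_Q\cup B_{Q'}\subset\tfrac12C_2B_Q,\qquad C_2B_Q\subset C_3B_Q\cap C_3B_{Q'}.$$
Put $\ve_Q=\beta(\xi_Q,C_3r_Q)$ if $4C_3r_Q\leq1$, and $\ve_Q=1$ otherwise. Call $Q$ good if
$\ve_Q\leq\ve_0$, where $\ve_0=\ve_0(n,M)$ is small. For good $Q$, let $G_Q=\{\lambda_Q<0\}$ attain
$\beta(\xi_Q,C_3r_Q)$, with $\lambda_Q$ affine and $|\nabla\lambda_Q|=1$.

By \eqref{cork}, $G_Q$ meets $B_Q$. It misses $4Q$, since otherwise it would contain a fixed
fraction of $5Q\subset\Omega^*$. Thus $\partial G_Q$ meets $B_Q$, and $\lambda_Q\approx r_Q$ on
$3Q$. Set $w_Q=\lambda_Q^2/2$. Lemma~\ref{lemhalf}, applied in $C_2B_Q$, gives \eqref{compat}. So
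Lemma~\ref{lemglue} applies.

If $4C_3r_Q\leq1$, then $\ve_Q\lesssim\beta(x,r)$ on $Q\times(2C_3r_Q,4C_3r_Q)$, and these sets are
disjoint. Hence \eqref{gluesum} gives
$\int_{B(\xi,4)}|g|^pd^{-\alpha p}\,dx\lesssim1+\cB(\Omega)$ for $\xi\in\partial\Omega$. Apply
Lemma~\ref{lemback} with $t=4$.
\end{proof}

\begin{rem}\label{remcusp}
Let $\Omega$ be the interior of the deltoid, whose exterior is the conformal image of
$\{|\zeta|>1\}$ under $z=\zeta+\frac12\zeta^{-2}$. This is a classical example in the theory of
quadrature domains. For $|\zeta|=1$ we have
$$\bar z-\tfrac12z^2=\tfrac12\zeta^{-1}-\tfrac18\zeta^{-4}.$$
Let $f$ be given by the left side in $\Omega$ and by the right side outside. Then $f$ is
continuous, $f(\infty)=0$ and $\bar\partial f=\chi_\Omega$. Hence $B\chi_\Omega=\partial f=-z$ in
$\Omega$. However, $N$ jumps at the three cusps, and for every small $r$ there are points $x$ near a
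cusp with $\beta(x,r)\gtrsim1$. So for $\alpha p\geq2$ the conclusions of Theorem~\ref{thmunif} and
Corollary~\ref{corca} fail for this domain.
\end{rem}

\section{Chord-arc domains and quasidisks}\label{sec7}

In this section $\diam\Omega=1$, and \eqref{cork} also holds for $\Omega^*$ when
$\xi\in\partial\Omega$ and $r\leq1$, possibly with a smaller $c_1$. This is the case for chord-arc
domains and for quasidisks. For $\xi\in\partial\Omega$, let $\{\lambda_{\xi,r}<0\}$ attain
$\beta(\xi,r)$, where now $\lambda_{\xi,r}$ denotes an affine function with unit gradient and
$|\lambda_{\xi,r}(\xi)|\leq r$. If $\xi,\xi'\in\partial\Omega$ and $|\xi-\xi'|\leq r\leq1$, then
\begin{equation}\label{chain}
\sup_{B(\xi',r)}|\lambda_{\xi',r}-\lambda_{\xi,2r}|\lesssim r\,\beta(\xi,2r).
\end{equation}
This is trivial unless $\beta(\xi,2r)$ is small. In that case $\beta(\xi',r)\leq2^n\beta(\xi,2r)$ is
small too. Both functions are then negative at the center of the interior ball in $B(\xi',r)$
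given by \eqref{cork}, and positive at the center of the exterior one. So Lemma~\ref{lemhalf}
applies with $\tau=1-c_1$.

Since $\lambda_{\xi',t}(\xi')\to0$ as $t\to0$, summing \eqref{chain} over dyadic scales gives
\begin{equation}\label{height}
|\lambda_{\xi,2r}(\xi')|\lesssim\int_0^{6r}\beta(\xi',t)\,dt
\qquad\text{for }|\xi-\xi'|\leq r\leq1.
\end{equation}

\begin{proof}[\bf Proof of Corollary \ref{corca}]
By scaling, we may assume $\diam\Omega=1$. The quantity $r^n\beta(x,r)$ increases with the ball
$B(x,r)$, and it vanishes if $d(x)\geq r$. So the Ahlfors regularity of $\sigma$ gives
\begin{equation}\label{bsigma}
1+\cB(\Omega)\approx1+\int_{\partial\Omega}\int_0^1\beta(\xi,r)^p\,\frac{dr}{r^{\alpha p}}\,d\sigma(\xi).
\end{equation}
By Theorem~\ref{thmunif}, it is enough to compare this with $1+\|N\|_{\dot B_{p,p}^s}^p$.

Every point of $\partial\Omega$ belongs to the measure theoretic boundary. By the theorems of De
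Giorgi and Federer \cite[Chapter 5]{EG}, $\nabla\chi_\Omega=-N\sigma$, and at $\sigma$-a.e.\ $\xi$
the blow-ups of $\Omega$ converge in $L^1_{loc}$ to the half-space with outer normal $N(\xi)$. At
such points $\nabla\lambda_{\xi,t}\to N(\xi)$ as $t\to0$. Applying \eqref{chain} to the gradients and
summing, we get for a.e.\ $\xi,\xi'$
$$|N(\xi)-N(\xi')|\lesssim\int_0^{6|\xi-\xi'|}\bigl(\beta(\xi,t)+\beta(\xi',t)\bigr)\frac{dt}t.$$
By symmetry and Ahlfors regularity,
$$\|N\|_{\dot B_{p,p}^s(\partial\Omega)}^p\lesssim\int_{\partial\Omega}\int_0^2
\Bigl(\int_0^{6r}\beta(\xi,t)\frac{dt}t\Bigr)^p\frac{dr}{r^{\alpha p}}\,d\sigma(\xi).$$
Since $\alpha p>1$, Hardy's inequality bounds this by the right side of \eqref{bsigma}.

For the converse we claim that, for every unit vector $e$,
\begin{equation}\label{excess}
\beta(\xi,r)\lesssim r^{1-n}\int_{B(\xi,\sqrt n\,r)}|N-e|\,d\sigma.
\end{equation}
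Assume $\xi=0$, $r=1$, $e=e_n$, and let $\ve$ be the integral. We may suppose $\ve<1/4$. For
$|t|<1$, let $\phi(t)$ be the mean of $\chi_\Omega$ on $(-1,1)^{n-1}\times\{t\}$. In $(-1,1)^n$, the
horizontal gradient of $\chi_\Omega$ and the positive part of $\partial_n\chi_\Omega$ have mass at
most $\ve$. The first fact and Poincar\'e's inequality on the slices give
$\int\phi(1-\phi)\,dt\lesssim\ve$. The second gives $\phi(t')\leq\phi(t)+\ve$ for a.e.\ $t<t'$. Let
$t_0$ be the essential supremum of $\{\phi\geq1/2\}$, or $t_0=-1$ if this set is null. Then
$\phi\geq1/4$ a.e.\ to the left of $t_0$, and $\phi<1/2$ a.e.\ to the right. So
$|\phi-\chi_{(-1,t_0)}|\leq4\phi(1-\phi)$, and the half-space $\{x_n<t_0\}$ proves \eqref{excess}.

Finally, take $e=N(\xi)$ in \eqref{excess}. By H\"older's inequality and Fubini's theorem, the
integral in \eqref{bsigma} is at most $C\|N\|_{\dot B_{p,p}^s(\partial\Omega)}^p$.
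\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{corqd}]
(a) For integer $\alpha$, the condition is sufficient by \cite[Theorem 1.2]{Pr}. For $\alpha<1$ and
$\alpha p>2$, \cite[Theorem 1.1]{PS} says that $B_\Omega$ is bounded as soon as
$B\chi_\Omega\in W^{\alpha,p}(\Omega)$, and Corollary~\ref{corca} provides this.

Conversely, if $B_\Omega$ is bounded, then $B\chi_\Omega\in W^{\alpha,p}(\Omega)$.
Theorem~\ref{thmunif}, applied with smoothness $\min(\alpha,1)$, gives $\beta(\xi,r)\leq Cr^\delta$
for $\xi\in\partial\Omega$, where $\delta=\min(\alpha,1)-2/p>0$. Fix $\xi_0\in\partial\Omega$ and a
small dyadic number $r_0$, and put $e=\nabla\lambda_{\xi_0,2r_0}$. For distinct
$\xi,\xi'\in\partial\Omega\cap B(\xi_0,r_0/8)$, take a dyadic $r$ with $r/2<|\xi-\xi'|\leq r$. By
\eqref{chain}, $|\nabla\lambda_{\xi,2r}-e|\leq Cr_0^\delta$. By \eqref{height}, applied to $\xi'$ and
to $\xi$, we have $|(\xi-\xi')\cdot\nabla\lambda_{\xi,2r}|\leq Cr^{1+\delta}$. So
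$|(\xi-\xi')\cdot e|\leq\frac12|\xi-\xi'|$ if $r_0$ is small. Near $\xi_0$, the Jordan curve
$\partial\Omega$ is thus contained in a Lipschitz graph, and hence agrees with it. So $\Omega$ is a
Lipschitz domain.

If $\alpha\leq1$, we conclude by Corollary~\ref{corca}. If $\alpha=k\geq2$, Theorem~\ref{thmlip}
gives $A_i\in B_{p,p}^{k+1-1/p}\subset C^k$. Then $N$, being a smooth function of $A_i'$, lies in
$B_{p,p}^{k-1/p}$ in the graph variable. The passage to arc length is a $C^k$ diffeomorphism, which
preserves this space.

(b) Let $\Gamma=\partial\Omega$. For a dyadic square $Q$, let $\beta_\Gamma(Q)$ be the width of the
thinnest strip containing $\Gamma\cap3Q$, divided by $\ell(Q)$. By \cite{Bi}, the following are
equivalent for a closed Jordan curve: it is Weil--Petersson; $\sum_Q\beta_\Gamma(Q)^2<\infty$; it
is chord-arc and its unit tangent lies in $H^{1/2}=B_{2,2}^{1/2}$. The last condition implies
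$B\chi_\Omega\in W^{1,2}(\Omega)$, by Corollary~\ref{corca}.

Conversely, let $B\chi_\Omega\in W^{1,2}(\Omega)$, so that $\cB(\Omega)<\infty$ for $\alpha=1$ and
$p=2$. Suppose that $\ell(Q)\leq1/100$ and $\xi\in\Gamma\cap3Q$. Use \eqref{height} with
$r=5\ell(Q)$, the Cauchy--Schwarz inequality, and the bound
$\beta(\xi',t)^2\lesssim t^{-2}\int_{B(\xi',t)}\beta(x,2t)^2dx$. We obtain
$$\beta_\Gamma(Q)^2\lesssim\int_0^{60\ell(Q)}\!\!\int_{63Q}\frac t{\ell(Q)}\,\beta(x,t)^2\,
\frac{dx\,dt}{t^3}.$$
For fixed $(x,t)$, the sum of $t/\ell(Q)$ over the squares with $x\in63Q$ and $t\leq60\ell(Q)$ is
bounded. So these squares contribute at most $C\cB(\Omega)$ to $\sum_Q\beta_\Gamma(Q)^2$. The larger
squares contribute a convergent geometric series. Hence $\Gamma$ is Weil--Petersson.
\end{proof}

\end{document}
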